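\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\vol{\mathrm{vol}}
\newcommand\sys{\mathrm{sys}_{1}}
\newcommand\sysg{\mathrm{sysg}}
\newcommand\HH{\mathbb{H}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Coverings with large systole]{Coverings of arithmetic hyperbolic manifolds with systole of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed arithmetic hyperbolic $n$-manifold of the first type has a tower of finite coverings $M_i$ with
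$$\sys(M_i)\geq\Big(\frac{1}{n-1}-o(1)\Big)\log(\vol(M_i)).$$
For $n\geq 6$ this improves the constant $\frac{8}{n(n+1)}$ obtained by Murillo for congruence coverings. No sequence of closed hyperbolic $n$-manifolds has a constant larger than $\frac{2}{n-1}$, so the dependence on the dimension is optimal up to a factor $2$. We deduce better estimates for the systolic genus and for the distance of homological codes.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic $n$-manifold and let $\sys(M)$ be its \emph{systole}, the least length of a closed geodesic. Since $M$ contains an embedded ball of radius $\sys(M)/2$, we have
\begin{equation}\label{upper}
\sys(M)\leq\frac{2}{n-1}\log(\vol(M))+c_n .
\end{equation}
The examples known to come closest to this bound are arithmetic. P.~Buser and P.~Sarnak \cite{BS94} found congruence surfaces whose systole is at least $\frac43$ times the logarithm of the area, up to an additive constant. M.~Katz, M.~Schaps and U.~Vishne \cite{KSV07} extended this to all compact arithmetic surfaces, and obtained the constant $\frac23$ in dimension $3$. In arbitrary dimension, P.~Murillo \cite{Mur19} proved that the principal congruence coverings $M_I$ of an arithmetic manifold of the first type satisfy
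\begin{equation}\label{previous}
\sys(M_I)\geq\frac{8}{n(n+1)}\log(\vol(M_I))-c
\end{equation}
when the ideal $I$ is prime to a fixed finite set of primes. In the appendix of that paper, C.~D\'oria and Murillo show that the constant is sharp along prime ideals. To our knowledge \eqref{previous} has remained the best lower bound for hyperbolic manifolds of dimension $n\geq4$; see the recent survey \cite{Mur26}.

The constants in \eqref{upper} and \eqref{previous} have different orders of magnitude, $1/n$ and $1/n^2$. In this paper we show that the correct order is $1/n$. We prove that every closed arithmetic hyperbolic $n$-manifold of the first type has a tower of finite coverings $M_i$ such that
\begin{equation}\label{result}
\sys(M_i)\gtrsim\frac{1}{n-1}\log(\vol(M_i)),\qquad \vol(M_i)\to\infty .
\end{equation}
Here $X_i\gtrsim Y_i$ means $X_i\geq(1-o(1))Y_i$. The precise statement, which gives a covering for every large prescribed systole, is Theorem~\ref{main}. The constant in \eqref{result} exceeds the one in \eqref{previous} for all $n\geq6$, and their ratio is larger than $(n+2)/8$.

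Inequality \eqref{result} is the analogue of the bound of Erd\H{o}s and Sachs \cite{ES63} for the girth of regular graphs, which is also one half of the bound given by counting the points of a ball. For surfaces, the constant $1$ was reached by combinatorial constructions by B.~Petri and A.~Walker \cite{PW18}, and in every large genus by Y.~Cai \cite{Cai26}. We do not close the remaining factor $2$, which is open for surfaces as well. For $n\leq5$ the constant in \eqref{previous} is still the larger one, and, unlike \cite{Mur19}, we treat only closed manifolds.

Let us describe the approach. Our starting point is the theorem of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite{GHSSV09} that random Cayley graphs of $\SL_2(\FF_p)$ attain one third of the Erd\H{o}s--Sachs bound. M.~Liu and B.~Petri \cite{LP23} carried it over to random regular coverings of surfaces. In higher dimension, random homomorphisms can be obtained from the free quotients that come from totally geodesic hypersurfaces, as in the work of J.~Millson \cite{Mil76} and A.~Lubotzky \cite{Lub96}. Such a quotient does not detect the geodesics that miss the hypersurface. We therefore use many translates of one hypersurface by the commensurator, chosen so that \emph{every} long geodesic segment crosses \emph{almost all} of them. In a congruence covering of small degree, each short closed geodesic then gives a non-trivial word in almost all of the corresponding free groups. We map these groups randomly and independently to $\SL_2(\FF_p)$. A union bound gives at once the constant $\frac{1}{3(n-1)}$. To remove the factor $3$, we show that the geodesics whose words are unusually likely to become trivial have many repeated letters, and that there are few such geodesics.

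Section~\ref{prelim} contains the definitions and the construction of the free quotients. The translates are chosen in Section~\ref{translates}. In Section~\ref{words} we estimate the probability that a word is trivial in $\SL_2(\FF_p)$, and in Section~\ref{counting} we count closed geodesics according to the repetitions in their words. The main theorem is proved in Section~\ref{proof}. In Sections~\ref{genus} and~\ref{codes} we return to the two applications considered in \cite{Mur19}, the systolic genus and homological codes.

\section{Preliminary material}\label{prelim}

\subsection{Arithmetic hyperbolic manifolds of the first type}
Let $k\subset\mathbb{R}$ be a totally real number field of degree $d$, with ring of integers $\OO_k$. Let $f$ be a quadratic form on $k^{n+1}$, $n\geq 2$, of signature $(n,1)$ and such that $f^\sigma$ is positive definite for every other embedding $\sigma\colon k\to\mathbb{R}$. Denote its bilinear form by $\langle\cdot,\cdot\rangle$. We take for $\HH^n$ one component of $\{x\in\mathbb{R}^{n+1}: f(x)=-1\}$ and fix a point $o\in\HH^n$. Put
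$$G=\SO_f(\mathbb{R})^\circ,\qquad G_k=G\cap\GL_{n+1}(k),\qquad \Gamma_f=G\cap\GL_{n+1}(\OO_k).$$
The group $\Gamma_f$ is a lattice in $G$. It is commensurable with $g\Gamma_fg^{-1}$ for every $g\in G_k$, and $G_k$ is dense in $G$, as one sees from the Cayley transform. We refer to \cite{Mor15} for these facts.

A hyperbolic manifold $M=\Gamma_M\backslash\HH^n$ is \emph{arithmetic of the first type} if, after conjugation, $\Gamma_M$ is commensurable with some $\Gamma_f$. Closed examples exist in every dimension, for instance with $f=x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$. From now on $M$ is a closed manifold of this kind, so $\Gamma_f$ is cocompact.

For a subgroup $\Gamma\leq\Gamma_f$ and a positive integer $q$, let $\Gamma(q)$ be the kernel of the reduction of $\Gamma$ modulo $q\OO_k$. There are $q^D$ matrices modulo $q$, where $D=d(n+1)^2$, and hence
$$[\Gamma:\Gamma(q)]\leq q^{D}.$$

\subsection{Hyperplanes and congruences}
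A vector $u$ with $f(u)>0$ defines the hyperplane $H_u=u^\perp\cap\HH^n$. For a positive element $a\in k$ we consider the $\Gamma_f$-invariant set
$$V_a=\{u\in\OO_k^{n+1}: f(u)=a\}.$$

\begin{lemma}\label{collar}
\begin{enumerate}
\item For each $r>0$, the number of $u\in V_a$ such that $H_u$ meets a ball of radius $r$ is bounded independently of the centre of the ball.
\item There is a constant $\kappa\geq0$, depending on $f$ and $a$, such that any two distinct vectors $u,u'\in V_a$ with $u\equiv u'\bmod q$ satisfy
$$\dist(H_u,H_{u'})\geq\log q-\kappa .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\dist(o,H_u)\leq r$. Then $|\langle u,o\rangle|\leq\sqrt a\sinh r$. The form $f(x)+2\langle x,o\rangle^2$ is positive definite, so the coordinates of $u$ are $O(e^r)$. Their images under the other embeddings $\sigma$ are $O(1)$, because $f^\sigma(u^\sigma)=\sigma(a)$. Only finitely many integral vectors satisfy these bounds, and (1) follows by cocompactness.

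For (2), let $r=\dist(H_u,H_{u'})$. After applying an element of $\Gamma_f$, both hyperplanes pass within distance $r+O(1)$ of $o$. A non-zero coordinate of $u-u'$ then has norm $O(e^r)$. It lies in $q\OO_k$, so its norm is at least $q$ in absolute value.
\end{proof}

For $r>0$ we denote by $q(r)$ the least power of $2$ larger than $e^{r+\kappa}$. Thus distinct vectors of $V_a$ that are congruent modulo $q(r)$ have hyperplanes at distance more than $r$. Moreover $q(r)\leq2e^{r+\kappa}$, and $q(r')$ divides $q(r)$ when $r'\leq r$.

\subsection{Wall systems and free quotients}
A \emph{wall system} is a subset $W\subset V_a$ in which distinct vectors have disjoint hyperplanes. We call these hyperplanes \emph{walls}. All geodesics will have unit speed. A geodesic $c$ \emph{crosses} $u\in W$ at time $t$ if $c(t)\in H_u$ and $c$ is not contained in $H_u$. The \emph{sign} of the crossing is the sign of the derivative of $\langle c(t),u\rangle$. The crossing is \emph{steep} if the angle between $c$ and $H_u$ is larger than $\pi/4$.

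Fix $q$, and let $F$ be the free group on the residues $\bar u$ modulo $q$ of the vectors $u\in W$. We call $\bar u$ the \emph{letter} of the crossing. For a bounded interval $U\subset\mathbb{R}$, let $w(U)$ be the word obtained by writing $\bar u^{\pm1}$, according to the sign, for each successive crossing of $c$ during $U$.

\begin{lemma}\label{free}
Suppose that $\Gamma\leq\Gamma_f$ preserves $W$. There is a homomorphism $\varphi\colon\Gamma(q)\to F$ with the following property. If $\gamma\in\Gamma(q)$ has an axis $c$, with $\gamma c(t)=c(t+\ell)$ and $\ell>0$, and if $c$ crosses some wall, then $\varphi(\gamma)$ is conjugate to $w([0,\ell))$.
\end{lemma}

\begin{proof}
For points $x,y$ outside the walls, let $w(x,y)\in F$ be the word read along the segment from $x$ to $y$. The walls are disjoint and locally finite, so their dual graph is a tree. Therefore $w(x,y)w(y,z)=w(x,z)$. The group $\Gamma(q)$ preserves letters and signs, so $w(\gamma x,\gamma y)=w(x,y)$. It follows that $\varphi(\gamma)=w(x_0,\gamma x_0)$ is a homomorphism for a fixed $x_0$, and that $\varphi(\gamma)$ is conjugate to $w(x,\gamma x)$ for any $x$ outside the walls. A geodesic that crosses a wall is not contained in any wall. Hence we can take $x$ on $c$, and then $w(x,\gamma x)$ is a cyclic permutation of $w([0,\ell))$.
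\end{proof}

\section{Translates of a totally geodesic hypersurface}\label{translates}

A wall system is in general avoided by many geodesics. The next proposition shows that a fixed long segment is crossed by most translates of the system. Commensurator translates of hyperplanes were used in \cite{BHW11} to cubulate these manifolds. What we need is a soft form of the equidistribution of Hecke points (see \cite{COU01}), and we give a direct proof.

\begin{proposition}\label{systems}
For every $\epsilon>0$ there are $a$, a length $L>0$, a finite index subgroup $\Gamma\leq\Gamma_M\cap\Gamma_f$, and $\Gamma$-invariant wall systems $W_1,\dots,W_J\subset V_a$, not necessarily distinct, with the following property. Every open geodesic segment of length $L$ in $\HH^n$ has a steep crossing with $W_j$ for at least $(1-\epsilon)J$ indices $j$.
\end{proposition}

\begin{proof}
Take $v\in\OO_k^{n+1}$ with $f(v)>0$. By Lemma~\ref{collar}, if $\Gamma_0$ is a principal congruence subgroup of $\Gamma_M\cap\Gamma_f$ of large level, then $W=\Gamma_0v$ is a wall system.

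Fix a geodesic $c_0$. Let $\Omega_L$ be the set of $x\in G$ such that $xc_0$ has a steep crossing with $W$ at some time in $(0,L)$. This set is non-empty, open and left $\Gamma_0$-invariant. The geodesic flow of $\Gamma_0\backslash\HH^n$ is ergodic, so the normalized Haar measure of $\Gamma_0\backslash\Omega_L$ tends to $1$ as $L\to\infty$. For large $L$ there is thus a continuous left $\Gamma_0$-invariant function $\rho\colon G\to[0,1]$ that vanishes outside $\Omega_L$ and has mean larger than $1-\epsilon$.

Consider the continuous real functions on $G$ that are left invariant under some subgroup commensurable with $\Gamma_0$. Each of them has a mean and an $L^2$-norm, computed with the probability Haar measure on the corresponding compact quotient. The group $G_k$ acts on these functions by $(g\rho)(x)=\rho(g^{-1}x)$, preserving means and norms.

Let $\mathcal C$ be the set of $\Gamma_0$-invariant functions that are uniform limits of convex combinations of the translates $g\rho$, $g\in G_k$. It contains $\rho$, and all its elements have the same mean. It is convex, closed and bounded. It is also equicontinuous for a left invariant metric on $G$, hence compact in $C(\Gamma_0\backslash G)$. So $\mathcal C$ has a unique element $\rho_*$ of least $L^2$-norm.

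For $g\in G_k$, the $\Gamma_0$-orbit of $g\rho_*$ is a finite set of functions with the same norm as $\rho_*$, and their average belongs to $\mathcal C$. By minimality and strict convexity of the norm, the orbit is a single function. Therefore $g\rho_*\in\mathcal C$, and $g\rho_*=\rho_*$ by uniqueness. As $G_k$ is dense in $G$, the function $\rho_*$ is a constant, which is larger than $1-\epsilon$.

Approximating $\rho_*$ by a convex combination with rational coefficients, we obtain $g_1,\dots,g_J\in G_k$ such that
$$\frac1J\sum_{j=1}^J\rho(g_j^{-1}x)>1-\epsilon\qquad\text{for all }x\in G.$$
Hence for every $x$ we have $g_j^{-1}x\in\Omega_L$ for at least $(1-\epsilon)J$ indices $j$. For these indices, the segment $xc_0((0,L))$ crosses steeply a hyperplane $H_u$ with $u\in g_jW$. Every segment of length $L$ has this form. To finish, choose a positive integer $\nu$ such that all the matrices $\nu g_j$ have entries in $\OO_k$, and put
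\[W_j=\nu g_jW,\qquad a=\nu^2f(v),\qquad \Gamma=\Gamma_0\cap\bigcap_j g_j\Gamma_0g_j^{-1}.\qedhere\]
\end{proof}

\section{Words in $\SL_2(\FF_p)$}\label{words}

We say that a letter $x$ \emph{occurs} in a word at each position occupied by $x$ or $x^{-1}$. Part (a) of the following lemma is a variant of \cite[Lemma 10]{GHSSV09}. We include a proof because the number of letters will not be bounded.

\begin{lemma}\label{prob}
Let $p\geq5$ be a prime and let $w$ be a word of length at most $K$. Replace its letters by independent uniform elements of $\SL_2(\FF_p)$.
\begin{enumerate}[label=(\alph*)]
\item If $w$ is reduced and non-empty, then $\PP(w=\pm1)\leq5K/p$.
\item If some letter occurs exactly once, then $w$ is uniformly distributed.
\item If some letter occurs exactly twice, with equal exponents, then $\PP(w=1)\leq10K/p^2$.
\item If $w$ is a cyclic permutation of $x^{\pm1}yx^{\mp1}y'$, where the letter $x$ occurs neither in $y$ nor in $y'$, then $\PP(w=1,\ y\neq\pm1)\leq3/p^2$.
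\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x_1,\dots,x_r$ be the letters, so $r\leq K$. We first check that $w$ is not identically scalar on the algebraic group $\SL_2^r$ in characteristic $p$. Choose rank one idempotents $E_1,\dots,E_r$ over $\overline{\FF}_p$ whose images and kernels are $2r$ distinct lines. For an indeterminate $t$, put
$$x_i=tE_i+t^{-1}(1-E_i),\qquad\text{so that}\qquad x_i^{-1}=t(1-E_i)+t^{-1}E_i .$$
The coefficient of $t^{|w|}$ in $w$ is a product of rank one idempotents. Since $w$ is reduced, the image of each factor differs from the kernel of the preceding one. The product therefore has rank one and is not scalar.

Now write
$$x_i=\begin{pmatrix}1&\alpha_i\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\beta_i&1\end{pmatrix}\begin{pmatrix}1&\delta_i\\0&1\end{pmatrix},\qquad \beta_i\neq0 .$$
This parametrizes bijectively the Zariski dense set of matrices with non-zero lower left entry. Hence one of $w_{12}$, $w_{21}$, $w_{11}-w_{22}$ is a non-zero polynomial of degree at most $3K$ in the parameters. By the Schwartz--Zippel lemma it vanishes on a proportion at most $3K/(p-1)$ of $(\FF_p\times\FF_p^\times\times\FF_p)^r$. The probability that some letter has lower left entry zero is at most $K/(p+1)$. The sum of these bounds is at most $5K/p$.

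(b) Condition on the other letters.

(c) Up to a cyclic permutation and the substitution $x\mapsto x^{-1}$, we have $w=xyxy'$ with $x$ absent from $y$ and $y'$. Then $w=1$ if and only if $(xy)^2=z$, where $z=y'^{-1}y$. Given the other letters, $xy$ is uniform. A non-central element of $\SL_2(\FF_p)$ has a centralizer of order at most $2p$, and so it has at most $2p$ square roots. The identity has two square roots. The square roots of $-1$ are the elements of trace zero, and there are at most $p^2+p$ of them. Finally $\PP(z=-1)\leq5K/p$: this follows from (a) unless $z$ is freely trivial, and in that case the probability is zero. Thus
$$\PP(w=1)\leq\frac{2p+(5K/p)(p^2+p)}{p(p^2-1)}\leq\frac{10K}{p^2}.$$

(d) Given the other letters, the values of $x^{\pm1}$ that solve $w=1$ form a coset of the centralizer of $y$, if there are any. When $y\neq\pm1$ this coset has at most $2p$ elements.
\end{proof}

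\section{The number of short closed geodesics}\label{counting}

Put $h=n-1$ and fix an integer $A\geq4$. Let $a$, $L$, $\Gamma$ and $W_1,\dots,W_J$ be given by Proposition~\ref{systems} with $\epsilon=A^{-2}$. The parameter $R$ will be large. The constants denoted by $C$ and the terms $o(R)$ may depend on all these data, but $C$ does not depend on $R$. Set
$$q=q(2R/A),\qquad N=\lceil\sqrt R\,\rceil,\qquad \tau_0=\frac{R}{AN}\leq\sqrt R .$$
Let $F_j$ and $\varphi_j\colon\Gamma(q)\to F_j$ be the free group and the homomorphism associated with $W_j$ and $q$. Letters of different groups $F_j$ are regarded as different.

Let $\mathcal S$ contain one representative of each $\Gamma(q)$-conjugacy class of non-trivial elements of $\Gamma(q)$ with translation length at most $R$. For each $\gamma\in\mathcal S$ we fix a parametrization $c$ of the axis, so that $\gamma c(t)=c(t+\ell)$ with $0<\ell\leq R$. We write $w_j(U)$ for the word of the crossings of $c$ with $W_j$ during $U$, and we put $w_j=w_j([0,\ell))$. By Lemma~\ref{collar}(1), the length of $w_j$ is at most $CR$.

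\subsection{Blocks and steps}
A geodesic crosses a hyperplane at most once. By the choice of $q$, two crossings of $c$ with the same letter are therefore more than $2R/A$ apart. Crossings exist, and their letters repeat with period $\ell$, so $\ell>2R/A$.

Divide the circle $\mathbb{R}/\ell\mathbb{Z}$ into $AN$ \emph{steps} $[(e-1)\tau,e\tau)$, $1\leq e\leq AN$, where $\tau=\ell/(AN)$. For large $R$ we have $L\leq\tau\leq\tau_0$. Group the steps into $A$ \emph{blocks} of $N$ consecutive steps. We identify steps and blocks with their indices, which do not depend on $\gamma$.

The \emph{window} of the step $e$ is the interval $(e\tau-L,e\tau)$. An index $j$ is \emph{active} in $e$ if $c$ has a steep crossing with $W_j$ in this window. In each step at most $J/A^2$ indices are not active. An index is \emph{good} if it is active in the last step of every block, so at most $J/A$ indices are not good.

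\begin{lemma}\label{reduced}
A letter occurs at most once in the union of two adjacent blocks. If $j$ is good, then $w_j(U)$ is reduced for every interval $U$, it is non-empty if $U$ contains a block, and $\varphi_j(\gamma)$ is conjugate to $w_j$.
\end{lemma}

\begin{proof}
Two adjacent blocks have total length at most $2R/A$, which proves the first assertion. If $j$ is good, every block contains a crossing with $W_j$. Consecutive crossings then lie in equal or adjacent blocks, and so they have different letters. The last assertion is Lemma~\ref{free}.
\end{proof}

For a step $e$, let $P(e)$ be the set of blocks, other than the block of $e$, that contain a crossing with the same letter as some steep crossing in the window of $e$. All the systems $W_1,\dots,W_J$ are taken into account in this definition. Lemma~\ref{reduced} gives the following property.
\begin{itemize}
\item[$(*)$] If $j$ is active in $e$, then $w_j$ has a letter that occurs once in the window of $e$ and otherwise only in blocks of $P(e)$, at most once in each.
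\end{itemize}

\subsection{Counting geodesics with repeated letters}
Let $\Delta$ be the diameter of $\Gamma\backslash\HH^n$. For each $\gamma\in\mathcal S$ choose elements $g_e\in\Gamma$, $e\in\mathbb{Z}$, such that
$$\dist(c(e\tau),g_eo)\leq\Delta,\qquad g_{e+AN}=\gamma g_e .$$
The \emph{increments} $s_e=g_{e-1}^{-1}g_e$ are periodic in $e$ and satisfy $\dist(o,s_eo)\leq\tau_0+2\Delta$. Since $\gamma=g_0(s_1\cdots s_{AN})g_0^{-1}$, the element $\gamma\in\mathcal S$ is determined by its increments and the coset $\Gamma(q)g_0$.

Let $\mathcal N(s_e)$ be the set of vectors in $V_a$ whose hyperplane passes within distance $\Delta$ of the segment $[o,s_eo]$. By Lemma~\ref{collar}(1) it has at most $C\sqrt R$ elements. By convexity of the distance function,
\begin{equation}\label{near}
g_{e-1}^{-1}u\in\mathcal N(s_e)\quad\text{whenever $c$ crosses $u$ during the step $e$.}
\end{equation}

\begin{proposition}\label{entropy}
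Let $\Lambda$ be a set of consecutive blocks, possibly all of them, and let an integer $b_\beta\in\{1,2,3\}$ be given for each $\beta\in\Lambda$. Consider the elements $\gamma\in\mathcal S$ such that
$$|P(e)\cap\Lambda|\geq b_\beta-1\quad\text{for every step $e$ of every block }\beta\in\Lambda .$$
For these elements, the sequence of increments of the steps of $\Lambda$ takes at most
$$\exp\Big(\frac{hR}{A}\sum_{\beta\in\Lambda}\frac1{b_\beta}+o(R)\Big)$$
values. If $\Lambda$ consists of all the blocks, the number of such $\gamma$ is at most $q^D$ times this quantity.
\end{proposition}

\begin{proof}
Given a linear order on $\Lambda$, call a step $e$ of $\Lambda$ \emph{old} if some block of $P(e)\cap\Lambda$ precedes the block of $e$, and \emph{new} otherwise. For a uniformly random order, a step of the block $\beta$ is new with probability at most $1/b_\beta$. So for each $\gamma$ we can choose an order with at most $N\sum_\beta1/b_\beta$ new steps.

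Let $q'=q(2\tau_0+2\Delta)$. Then $\log q'\leq C\sqrt R$, and $q'$ divides $q$ for large $R$. The residues of the $g_e$ modulo $q'$ are periodic in $e$. We record the chosen order, the set of new steps, and the residue of $g_e$ modulo $q'$ at the beginning of each block of $\Lambda$. The number of possible records is at most
$$A!\,2^{AN}(q')^{DA}=e^{o(R)}.$$
Fix a record. We reveal the increments block by block in the recorded order, and in their natural order within each block. When we reach the step $e$, the residue of $g_{e-1}$ modulo $q'$ is known.

If $e$ is new, we only use $\dist(o,s_eo)\leq\tau_0+2\Delta$. By comparison of volumes this leaves at most $Ce^{h\tau_0}$ possibilities for $s_e$.

Suppose that $e$ is old. Then in the window of $e$ there is a steep crossing of a vector $u$ that is congruent modulo $q$ to a vector crossed during a step $e'$ already revealed. By \eqref{near}, the residue of $u$ modulo $q'$ is that of an element of $g_{e'-1}\mathcal N(s_{e'})$. This leaves at most $AN\cdot C\sqrt R\leq CR$ possibilities for the residue of $u$, and hence for the residue of $u_0=g_{e-1}^{-1}u$. The hyperplane $H_{u_0}$ passes within distance $\tau_0+\Delta$ of $o$. By the choice of $q'$, the vector $u_0\in V_a$ is determined by its residue.

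The geodesic $g_{e-1}^{-1}c$ begins the step at a point $x$ with $\dist(x,o)\leq\Delta$, and it meets $H_{u_0}$ at a point $y$ with an angle $\theta>\pi/4$. Let $z$ be the orthogonal projection of $x$ to $H_{u_0}$. In the right triangle $xzy$ we have
$$\tanh\dist(y,z)=\cos\theta\,\tanh\dist(x,y)<1/\sqrt2,$$
so $\dist(y,z)<1$. The point $y$ is in the window, so $\dist(y,s_eo)\leq L+\Delta$. Since the projection is $1$-Lipschitz, $s_eo$ lies within distance $L+2\Delta+1$ of the projection of $o$ to $H_{u_0}$. Given $u_0$, there are thus at most $C$ possibilities for $s_e$. In total an old step contributes a factor $CR$.

Multiplying, each record corresponds to at most
$$(CR)^{AN}\exp\Big(h\tau_0N\sum_\beta\frac1{b_\beta}\Big)$$
sequences. As $\tau_0N=R/A$ and $(CR)^{AN}=e^{o(R)}$, the first assertion follows. For the second we also specify the coset $\Gamma(q)g_0$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

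We now compare the probabilities of Section~\ref{words} with the counts of Section~\ref{counting}.

\begin{theorem}\label{main}
Let $M$ be a closed arithmetic hyperbolic manifold of the first type and of dimension $n\geq2$, and let $\eta>0$. For every sufficiently large $R$ there is a finite covering $M_R\to M$ such that
$$\sys(M_R)>R\qquad\text{and}\qquad\vol(M_R)\leq e^{(n-1+\eta)R}.$$
\end{theorem}

\begin{proof}
It is enough to obtain the volume bound with $2\eta$ in place of $\eta$, and we may assume $\eta\leq1$. We keep the notation of Section~\ref{counting}. The integer $A$ will be chosen at the end, depending only on $n$, $d$ and $\eta$.

Put $E=(h+\eta)R/3$, and choose a prime $p$ with $e^{E/J}\leq p\leq2e^{E/J}$. Send all the letters to independent uniform elements of $\SL_2(\FF_p)$. This defines independent random homomorphisms $\psi_j\colon F_j\to\SL_2(\FF_p)$, and hence a homomorphism
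$$\Phi=(\psi_1\varphi_1,\dots,\psi_J\varphi_J)\colon\Gamma(q)\longrightarrow\SL_2(\FF_p)^J.$$
We will show that with positive probability $\ker\Phi$ contains no element of $\mathcal S$.

We write $X\preceq Y$ if $X\leq Y\exp(C_0R/A+o(R))$ for a constant $C_0$ that depends only on $n$ and $d$. For instance $q^D\preceq1$ and $(CR)^{2J}\preceq1$.

An element $\gamma\in\mathcal S$ has \emph{type} $1$, $2$ or $3$ according as $\min_e|P(e)|$ is $0$, $1$ or at least $2$. The type does not depend on the random choices. For each $\gamma$ we will select at most two steps, and $S$ will denote the set of good indices that are active in the selected steps. Then $|S|\geq(1-2/A)J$, so
\begin{equation}\label{size}
p^{-i|S|}\preceq e^{-iE}\qquad\text{for }i=1,2,3.
\end{equation}
By Lemma~\ref{reduced}, if $\Phi(\gamma)=1$ then $\psi_j(w_j)=1$ for every $j\in S$.

\medskip
\emph{Type $1$.} Select a step $e$ with $P(e)=\emptyset$. For $j\in S$, property $(*)$ gives a letter that occurs exactly once in $w_j$. By Lemma~\ref{prob}(b), independence and \eqref{size}, we have $\PP(\Phi(\gamma)=1)\preceq e^{-3E}$. Proposition~\ref{entropy} with all $b_\beta=1$ gives $|\mathcal S|\preceq e^{hR}$. The probability that $\ker\Phi$ contains an element of type $1$ is therefore $\preceq e^{-\eta R}$.

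\medskip
\emph{Type $3$.} For $j\in S$ the word $w_j$ is reduced and non-empty, so Lemma~\ref{prob}(a) gives $\PP(\Phi(\gamma)=1)\preceq e^{-E}$. By Proposition~\ref{entropy} with all $b_\beta=3$, the number of elements of type $3$ is $\preceq e^{hR/3}$. Their total contribution is $\preceq e^{-\eta R/3}$.

\medskip
\emph{Type $2$.} Among the steps $e$ with $|P(e)|=1$, select a step $e_0$ that minimizes the cyclic distance $m$ between the block of $e$ and the block in $P(e)$. Then $2\leq m\leq A/2$, the lower bound coming from Lemma~\ref{reduced}. Let $\Lambda$ be an arc of $m+1$ consecutive blocks that has these two blocks as its ends. Let $\Lambda^\circ$ be the non-empty set of its $m-1$ interior blocks. If some step $e_1$ of $\Lambda^\circ$ has $P(e_1)\cap\Lambda=\emptyset$, we select it as well and say that $\gamma$ has type $2$a. Otherwise $\gamma$ has type $2$b.

For $j\in S$, choose a letter $x_j$ given by $(*)$ for the step $e_0$. It occurs in $w_j$ once or twice, and only in the end blocks of $\Lambda$. Let $S'$ be the set of $j\in S$ for which it occurs twice with opposite exponents. For $j\in S'$, let $y_j$ be the word of the crossings with $W_j$ that lie strictly between the two occurrences, read along $\Lambda$. It is reduced and non-empty, since it includes all the crossings with $W_j$ in $\Lambda^\circ$. Lemma~\ref{prob} gives
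\begin{align}
\PP\big(\psi_j(w_j)=1\big)&\leq CR/p^2 &&\text{for }j\in S\setminus S',\label{p1}\\
\PP\big(\psi_j(w_j)=1,\ \psi_j(y_j)\neq\pm1\big)&\leq3/p^2&&\text{for }j\in S',\label{p2}\\
\PP\big(\psi_j(y_j)=\pm1\big)&\leq CR/p&&\text{for }j\in S'.\label{p3}
\end{align}

\medskip
\emph{Type $2$a.} For $j\in S'$, property $(*)$ for $e_1$ gives a letter that occurs exactly once in $y_j$. Hence $\psi_j(y_j)$ is uniform, and by \eqref{p2} the bound \eqref{p1} holds for all $j\in S$. So $\PP(\Phi(\gamma)=1)\preceq e^{-2E}$. By Proposition~\ref{entropy} with all $b_\beta=2$, the number of elements of type $2$ is $\preceq e^{hR/2}$. The total contribution is $\preceq e^{hR/2-2E}\leq e^{-\eta R/3}$.

\medskip
\emph{Type $2$b.} There are at most $A^2$ possible arcs, so we may fix $\Lambda$. Put $\mu=m/A\leq\frac12$. We need two counts.

First, every step $e$ of $\Lambda^\circ$ has $|P(e)|\geq2$. Indeed, $P(e)$ meets $\Lambda$, and if it consisted of a single block, that block would be at distance less than $m$ from the block of $e$. Apply Proposition~\ref{entropy} to the set of all blocks, with $b_\beta=3$ on $\Lambda^\circ$ and $b_\beta=2$ elsewhere. Then $\sum 1/b_\beta=A/2-(m-1)/6$, and
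\begin{equation}\label{count1}
\#\{\gamma\text{ of type $2$b with arc }\Lambda\}\preceq\exp\Big(hR\Big(\frac12-\frac\mu6\Big)\Big).
\end{equation}

Second, let $\mathcal Y$ be the set of all families of words $(y_j)_{j\in T}$, with $T\subset S'$, that arise from these elements $\gamma$. We claim that
\begin{equation}\label{count2}
|\mathcal Y|\preceq e^{h\mu R/2}.
\end{equation}
Apply Proposition~\ref{entropy} to $\Lambda$, with $b_\beta=2$ on $\Lambda^\circ$ and $b_\beta=1$ on the two end blocks. It shows that the number of sequences of increments along $\Lambda$ is $\preceq e^{h\mu R/2}$. Fix such a sequence. Lift $\Lambda$ to an interval of $\mathbb{R}$, let $g$ be the element $g_e$ at its beginning, and fix the coset $\Gamma(q)g$, for which there are at most $q^D$ choices. Let $u_j,u_j'\in W_j$ be the vectors crossed at the two occurrences of $x_j$. The word $y_j$ lists, in order and with signs, the walls of $W_j$ that separate $H_{u_j}$ from $H_{u'_j}$. It therefore depends only on the $\Gamma(q)$-orbit of the pair $(u_j,u_j')$. By \eqref{near} there are at most $CR$ possibilities for each of $g^{-1}u_j$ and $g^{-1}u_j'$. Since $2^Jq^D(CR)^{2J}\preceq1$, this proves \eqref{count2}.

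Call a set of indices $T$ \emph{small} if
$$|T|\log p\leq\Big(\frac{h\mu}{2}+\frac\eta3\Big)R,$$
and \emph{large} otherwise. For each $\gamma$, consider the random set
$$T(\gamma)=\{j\in S':\psi_j(y_j)=\pm1\}.$$
If $T(\gamma)$ is large for some $\gamma$, then there is a family $(y_j)_{j\in T}$ in $\mathcal Y$, with $T$ large, whose words are all sent to $\pm1$. By \eqref{p3}, independence and \eqref{count2}, the probability of this event is
$$\preceq e^{h\mu R/2}\,e^{-(h\mu/2+\eta/3)R}=e^{-\eta R/3}.$$
On the other hand, for a fixed $\gamma$ and a fixed $T\subset S'$, the bounds \eqref{p1}--\eqref{p3} and independence give
$$\PP\big(\Phi(\gamma)=1,\ T(\gamma)=T\big)\leq(CR)^Jp^{-2|S|+|T|}.$$
We sum over the small sets $T$ and over $\gamma$, using \eqref{size} and \eqref{count1}. The result is
\begin{align*}
&\preceq\exp\Big(hR\Big(\frac12-\frac\mu6\Big)-\frac{2(h+\eta)R}{3}+\Big(\frac{h\mu}2+\frac\eta3\Big)R\Big)\\
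&=\exp\Big(\frac{hR}{3}\Big(\mu-\frac12\Big)-\frac{\eta R}3\Big)\leq e^{-\eta R/3},
\end{align*}
because $\mu\leq\frac12$.

\medskip
Adding the contributions of all types, we obtain
$$\PP(\ker\Phi\cap\mathcal S\neq\emptyset)\leq\exp\Big(-\frac{\eta R}{3}+\frac{C_0R}{A}+o(R)\Big),$$
where $C_0$ depends only on $n$ and $d$. Choose $A$ so that $C_0/A<\eta/3$ and $2D/A<\eta$. For large $R$ this probability is less than $1$, and we fix $\Phi$ with $\ker\Phi\cap\mathcal S=\emptyset$. As $\ker\Phi$ is normal in $\Gamma(q)$, it contains no non-trivial element of translation length at most $R$. Thus $M_R=\ker\Phi\backslash\HH^n$ has systole larger than $R$. Finally,
$$\vol(M_R)\leq\vol(\Gamma\backslash\HH^n)\,q^Dp^{3J}\leq Ce^{(h+\eta+2D/A)R}\leq e^{(h+2\eta)R}$$
for large $R$.
\end{proof}

\begin{corollary}\label{tower}
Every closed arithmetic hyperbolic $n$-manifold of the first type has a tower of finite coverings $M_i$ such that $\sys(M_i)\to\infty$ and
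$$\sys(M_i)\gtrsim\frac1{n-1}\log(\vol(M_i)).$$
\end{corollary}

\begin{proof}
Let $M_0=M$, and obtain $M_i$ by applying Theorem~\ref{main} to $M_{i-1}$ with $\eta=1/i$ and some large $R\geq i$.
\end{proof}

\begin{corollary}
Let $s_n(V)$ be the supremum of the systoles of the closed hyperbolic $n$-manifolds of volume at most $V$. For every $n\geq2$,
$$\frac1{n-1}\leq\liminf_{V\to\infty}\frac{s_n(V)}{\log V}\leq\limsup_{V\to\infty}\frac{s_n(V)}{\log V}\leq\frac2{n-1}.$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $R=\log V/(n-1+\eta)$ and let $\eta$ tend to zero. The upper bound is \eqref{upper}.
\end{proof}

\emph{Remark}. The manifold $M_R$ is a regular covering of $\Gamma(q)\backslash\HH^n$, but the proof does not show that it is regular over $M$. The proof also gives no explicit rate for the error term in Corollary~\ref{tower}. Compactness is essential in Proposition~\ref{systems} and in the bound for the length of the words $w_j$, and we do not know whether Theorem~\ref{main} holds for manifolds with cusps.

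\section{Systolic genus of hyperbolic manifolds}\label{genus}

The \emph{systolic genus} $\sysg(M)$ is the least genus $g\geq1$ of a closed orientable surface whose fundamental group embeds in $\pi_1(M)$. M.~Belolipetsky bounded it from below in terms of the systole.

\begin{theorem}[{\cite[Theorem 5.1]{Bel13}}]\label{bel}
For every $\epsilon>0$, a closed hyperbolic $n$-manifold $M$ with sufficiently large systole satisfies $\sysg(M)\geq e^{(\frac12-\epsilon)\sys(M)}$.
\end{theorem}

Combining this with Corollary~\ref{tower} gives the following.

\begin{proposition}
Every closed arithmetic hyperbolic manifold of the first type and of dimension $n\geq3$ has a tower of finite coverings $M_i$ with $\vol(M_i)\to\infty$ and
$$\log\sysg(M_i)\gtrsim\frac{1}{2(n-1)}\log(\vol(M_i)).$$
\end{proposition}

For $n\geq6$ this improves the constant $\frac4{n(n+1)}$ of \cite[Section 7]{Mur19}. For $n\geq10$ it is also larger than the \emph{upper} bound $\frac{6}{n(n+1)}$ that holds for principal congruence coverings of prime level \cite[Proposition 5.3]{Bel13}.

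\section{Homological codes}\label{codes}

Let $M$ be a closed orientable hyperbolic manifold of even dimension $n\geq4$, with a fixed triangulation. Following L.~Guth and A.~Lubotzky \cite{GL14}, the lifted triangulation of a finite covering $M_i$ defines a quantum code on the $\mathbb{Z}_2$-chains of dimension $n/2$. Its length $N_i$ is proportional to $\vol(M_i)$, and its dimension is $\dim H_{n/2}(M_i,\mathbb{Z}_2)$. Its distance is the least weight of a non-trivial cycle or cocycle.

\begin{proposition}
If $M$ is arithmetic of the first type, the codes associated with the tower of Corollary~\ref{tower} have dimension at least $cN_i$, for some $c>0$ and all large $i$, and distance at least
$$N_i^{\frac{n-2}{4(n-1)}-o(1)}.$$
\end{proposition}

\begin{proof}
The injectivity radius $\sys(M_i)/2$ tends to infinity. By \cite[Corollary 1.4]{ABB17}, the quotient $b_{n/2}(M_i)/\vol(M_i)$ then converges to the middle $L^2$-Betti number of $\HH^n$, which is positive. The Betti number with coefficients in $\mathbb{Z}_2$ is at least as large, and this bounds the dimension.

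By \cite[Proposition 3]{GL14}, the distance is at least a constant times the least volume of a non-trivial $\mathbb{Z}_2$-cycle of dimension $n/2$. By Anderson's theorem \cite[Theorem 17]{GL14}, such a cycle has at least the volume of a ball of radius $\sys(M_i)/2$ in $\HH^{n/2}$. For large $i$ this volume is at least a constant times $\exp\big((n-2)\sys(M_i)/4\big)$. Now apply Corollary~\ref{tower}.
\end{proof}

The same argument applied to \eqref{previous} gives the exponent $\frac{2(n-2)}{n(n+1)}$. Among even dimensions this is largest for $n=4$, where it is the value $0.2$ found in \cite[Section 8]{Mur19}. Our exponent is larger than $0.2$ for all even $n\geq8$, and it tends to $\frac14$ as $n\to\infty$. Other constructions give codes with larger distance, so the interest of this bound lies in the geometric origin of the codes.

\end{document}
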